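# Every regular Stokes wave is spectrally unstable, at any amplitude, depth and constant vorticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every non-flat periodic travelling gravity water wave with constant vorticity is spectrally unstable, provided its surface is smooth, has no stagnation point, and satisfies the Taylor sign condition. The last two conditions are automatic for irrotational waves. The amplitude, the vorticity and the depth (finite or infinite) are arbitrary. Each such wave has infinitely many separate components of unstable spectrum.

## 1. Introduction

Computations suggest that all Stokes waves are unstable. Deconinck and Oliveras [5] conjectured that the spectrum contains an infinite sequence of small unstable components, or *isolas*, along the imaginary axis. The best previous results are the following.

- The Benjamin–Feir instability [1] of small irrotational waves in sufficiently deep water was proved by Bridges–Mielke [2] and Nguyen–Strauss [3], and fully described by Berti–Maspero–Ventura [4].
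- The first isola of small waves was obtained by Hur–Yang [6] and, in deep water, in [4]. Berti–Corsi–Maspero–Ventura [7] obtain any prescribed finite number of isolas. They require finite depth outside a discrete set, and a smallness condition depending on that number. Small waves are also unstable to three-dimensional perturbations [8].
- Chen–Nguyen [9] proved that constant vorticity can suppress the Benjamin–Feir instability and determined the stability diagram; see also [10, 11]. Hsiao–Hur–Yang [11] proved that small waves are unstable for every constant vorticity in infinite depth, and under explicit index conditions in finite depth.
- For steep waves there are computations, and normal forms near special waves [12]. To my knowledge there is no general instability theorem beyond small amplitude.

### Setting

Normalize gravity and density to one and move with the wave. The fluid occupies an $L$-periodic domain $\Omega\subset\mathbb C$ below a simple curve $\mathcal S$. It has a flat bottom $y=-d$ or is infinitely deep. The steady periodic velocity has constant vorticity $\gamma\in\mathbb R$, so
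$$u_1-iu_2=F(z)-\gamma y,\qquad z=x+iy,$$
with $F$ holomorphic. In finite depth $F$ is real on the bottom, and in infinite depth it is bounded. The curve $\mathcal S$ is a streamline on which the pressure $p$ is constant.

Call the wave **regular** if $\mathcal S$ is real-analytic, $F$ is holomorphic across it, and
$$|u|>0,\qquad -\partial_np>0\qquad\text{on }\mathcal S .$$
For classical solutions, analyticity follows from $|u|>0$ [13]. For non-flat classical irrotational waves, both inequalities follow from Hopf's lemma, applied to the stream function and to the superharmonic pressure. The small waves of [9–11] are regular by continuity. We do not assume that $\mathcal S$ is symmetric or a graph.

After a reflection, surface particles move to the right. Parametrize $\mathcal S$ by a particle path $z(t)$, with $z(t+T)=z(t)+L$. Put $v=\dot z$ and $Y=\operatorname{Im}z$. With a suitable origin of height, the Euler and Bernoulli equations give
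$$\dot v=i\rho v-i,\qquad |v|^2=-2Y,\qquad \rho:=-\partial_np/|v|>0. \tag{1}$$

As in the works cited, perturbations preserve the vorticity. Consider one with growth exponent $\lambda$, complex potential $\phi+i\chi$, and normal surface displacement $m/|v|$. Its pressure is $-(\lambda\phi+u\cdot\nabla\phi+\gamma\chi)$. The linearized surface conditions are therefore
$$(\lambda+\partial_t)m+\partial_t\chi=0,\qquad(\lambda+\partial_t)\phi+\gamma\chi+\rho m=0. \tag{2}$$
Here $t$ is the coordinate along $\mathcal S$, and $\chi$ vanishes on the bottom or decays with depth.

A *Bloch eigenvalue* is a $\lambda$ for which (2) has a nonzero solution with
$$(m,\phi)(t+T)=e^{i\theta}(m,\phi)(t),\qquad \theta\in\mathbb R\setminus2\pi\mathbb Z.$$
The *unstable spectrum* is the part of the closure of the set of Bloch eigenvalues lying in $\operatorname{Re}\lambda>0$.

**Theorem 1.** *Consider any non-flat regular wave, with any constant vorticity, in finite or infinite depth. For every $\delta>0$ there are Bloch eigenvalues $\lambda_n$ with*
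$$|\operatorname{Im}\lambda_n|\to\infty,\qquad \operatorname{Re}\lambda_n\ge\exp\big(-|\operatorname{Im}\lambda_n|^{1/2+\delta}\big).$$
*They lie in distinct bounded components of the unstable spectrum. Each has an eigenfunction whose spatial period is an integer multiple of $L$.*

In particular, every smooth irrotational Stokes wave is unstable and has infinitely many isolas. The same holds for all the Benjamin–Feir stable waves of [9], with no exceptional depth or vorticity. The theorem concerns linear instability, and it does not cover the extreme wave with a corner.

The proof has three parts. At high frequency, (2) is exponentially close to a Hill equation, and every gap of that equation which is not extremely small produces an isola (§§2–3). If all high gaps were extremely small, the solutions of the Hill equation would be meromorphic in the whole plane (§4). For a water wave, this forces a flat surface (§5).

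Throughout, $c,C$ denote positive constants that may depend on the wave.

## 2. A Hill equation on the free surface

Map a strip of depth $h$, or a half-plane, conformally onto $\Omega$, with period $2\pi$. Let $\alpha$ be the boundary coordinate and set
$$J=dt/d\alpha>0,\qquad D=-i\partial_\alpha,\qquad D_t=-i\partial_t=J^{-1}D.$$
The functions $J$ and $\rho$ are periodic and analytic. We have $\chi=i\Theta\phi$, where $\Theta=\tanh(hD)$, or $\Theta=\operatorname{sgn}D$ in infinite depth.

Write $\lambda=-iE$, so that instability means $\operatorname{Im}E>0$. For $0\le\eta\le1$, put $\Theta_\eta=1+\eta(\Theta-1)$ and
$$\mathcal A_\eta(m,\phi)=\big(D_tm+iD_t\Theta_\eta\phi,\ \ D_t\phi+\gamma\Theta_\eta\phi-i\rho m\big).$$
This operator acts on pairs of $L^2$ Bloch functions with multiplier $e^{i\theta}$, with domain $H^1\times H^1$. Problem (2) is $\mathcal A_1U=EU$.

The equation $\mathcal A_0U=EU$ is an ODE. With $n=e^{-iEt}(m+i\phi)$, it becomes $\dot n=Ee^{-iEt}\phi$ together with
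$$\ddot n-i(\rho-\gamma)\dot n+E\rho n=0. \tag{3}$$
Put
$$\xi=\int_0^t\rho^{1/2},\qquad \ell=\xi(T),\qquad g=\rho^{1/4}\exp\Big(-\frac i2\int_0^t(\rho-\gamma)\Big),\qquad\psi=gn.$$
Primes will denote $\xi$-derivatives. Equation (3) reads $(g^2n')'+Eg^2n=0$, or
$$-\psi''+q\psi=E\psi,\qquad q=g''/g. \tag{4}$$
The potential $q$ is complex, analytic and $\ell$-periodic.

For $E=k^2$, let $N(k)$ be the monodromy matrix of (4), acting on $(\psi,\psi'/k)$. It has determinant one, and the standard Volterra estimate gives
$$N(k)=\cos(k\ell)I+\sin(k\ell)\mathsf J+O\big(e^{\ell|\operatorname{Im}k|}/|k|\big),\qquad \mathsf J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}. \tag{5}$$
Let $\Delta(E)=\frac12\operatorname{tr}N(k)$ and $\beta=\frac12\int_0^T(\rho-\gamma)\,dt$. The monodromy of $\mathcal A_0U=EU$ is conjugate to $e^{i(ET+\beta)}N(k)$. Its characteristic determinant at $e^{i\theta}$ is $-2e^{i(\theta+ET+\beta)}\mathcal D_\theta(E)$, where
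$$\mathcal D_\theta(E)=\Delta(E)-\cos(ET+\beta-\theta).$$
The eigenvalues of $\mathcal A_0$, counted with algebraic multiplicity, are thus the zeros of $\mathcal D_\theta$ [14, Ch. I].

The next lemma defines the size $\varepsilon_j$ of the $j$-th gap.

**Lemma 2.** *For large $j$ there are real numbers $k_j=j\pi/\ell+O(1/j)$ and $0\le\varepsilon_j=O(1/j)$ such that, with $E_j=k_j^2$,*
$$\|N(k_j)-(-1)^jI\|\le C\varepsilon_j,$$
$$(-1)^j\Delta(E_j+x)=\cosh\varepsilon_j+O\big(\varepsilon_j|x|/j+|x|^2/j^2\big)\qquad(x\in\mathbb C,\ |x|\le1). \tag{6}$$

*Proof.* For $E>0$, differentiation shows that (3) conserves
$$H=\gamma|n|^2+2\operatorname{Im}(\bar n\dot n)+|\dot n|^2/E .$$
In the variables $X=(\psi,\psi'/k)$ this form has periodic coefficients, and
$$H/k=2\operatorname{Im}(\bar X_1X_2)+O(|X|^2/k).$$
So $N(k)$ preserves a Hermitian form with matrix $H_k=H_\infty+O(1/k)$, where $H_\infty=-i\mathsf J$.

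Let $S_k=(H_\infty^{-1}H_k)^{1/2}=I+O(1/k)$, so that $S_k^*H_\infty S_k=H_k$. Then $\tilde N=S_kNS_k^{-1}$ preserves $H_\infty$ and has determinant one. Hence $\tilde N$ is real.

By (5), the continuous function $\tilde N_{12}-\tilde N_{21}=2\sin k\ell+O(1/k)$ has a zero $k_j=j\pi/\ell+O(1/j)$. There $\tilde N$ is symmetric, with eigenvalues $(-1)^je^{\pm\varepsilon_j}$. This proves the first estimate.

The first two $k$-derivatives of $N$ are bounded near the real axis, by (5) and Cauchy's inequalities. Since $\operatorname{tr}(N^{-1}\partial_kN)=0$, we get $\operatorname{tr}\partial_kN(k_j)=O(\varepsilon_j)$. Taylor's formula gives (6). ∎

## 3. Gaps produce isolas

**Lemma 3.** *There is $c_0>0$ with the following property, uniformly in $\theta$ and $\eta$. If $E$ is an eigenvalue of $\mathcal A_\eta$ with $|\operatorname{Im}E|\le1$ and $\omega=\operatorname{Re}E$ large, then $|\mathcal D_\theta(E)|\le e^{-c_0\omega}$.*

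*Proof.* Let $U=(m,\phi)$ be an eigenfunction with norm one in $L^2(d\alpha)$. Then
$$(EJ-D)m=iD\Theta_\eta\phi,\qquad (EJ-D)\phi=\gamma J\Theta_\eta\phi-i\rho Jm. \tag{7}$$
Let $a=\frac14\min J$, let $\Pi$ project onto frequencies at most $a\omega$, and set
$$W=\exp\big(\nu\min\{(a\omega-D)_+,\ a\omega\}\big).$$
For multiplication by an analytic periodic function $f$,
$$\|WfW^{-1}-f\|\le\sum_l|\hat f_l|(e^{\nu|l|}-1).$$
We can therefore fix $\nu>0$, independent of $\omega$, so that $J_W=WJW^{-1}$ satisfies $\|J_W-J\|\le a$ and $W\rho JW^{-1}$ is uniformly bounded.

On the range of $\Pi$, the operator $B=\Pi(EJ_W-D)\Pi$ satisfies $\operatorname{Re}\langle Bf,f\rangle\ge a\omega\|f\|^2$. Hence
$$\omega\|f\|+\|Df\|\le C\|Bf\|.$$
Apply $\Pi W$ to (7), noting that $W(1-\Pi)=1-\Pi$. For $f_1=\Pi Wm$ and $f_2=\Pi W\phi$ we obtain
$$\omega\|f_1\|\le C(\|Df_2\|+\omega),\qquad \omega\|f_2\|+\|Df_2\|\le C(\|f_1\|+\|f_2\|+\omega).$$
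Thus $\|f_2\|_{H^1}\le C\omega$ for large $\omega$.

At frequencies at most $a\omega/2$ we have $W\ge e^{\nu a\omega/2}$. At frequencies $k\ge a\omega/2$, the symbol of $\Theta-1$ is $O(e^{-ck})$. Consequently $\|(\Theta-1)\phi\|_{H^1}\le Ce^{-c\omega}$, and so
$$\|(\mathcal A_0-E)U\|\le Ce^{-c\omega}.$$
By (4), the fundamental matrix of $\mathcal A_0-E$ and its inverse are polynomially bounded in $\omega$ over one period. Variation of constants and Cramer's rule give $|\mathcal D_\theta(E)|\le C\omega^C\|(\mathcal A_0-E)U\|$. ∎

Each $\mathcal A_\eta-E$ is Fredholm of index zero, because its principal part is $D_t$ composed with an invertible triangular operator. Lemma 3 and the continuity of Riesz projections in $\eta$ give a counting principle.

**(C)** Suppose a disc lies in the region of Lemma 3, and $|\mathcal D_\theta|>e^{-c_0\operatorname{Re}E}$ on its boundary. Then it contains as many eigenvalues of $\mathcal A_1$ as zeros of $\mathcal D_\theta$, counted with multiplicity.

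**Proposition 4.** *There is $c_1>0$ such that the following holds if $j$ is large and $\varepsilon_j\ge e^{-c_1j^2}$. For all $\theta$ in an open interval, $\mathcal A_1$ has an eigenvalue with*
$$|E-E_j-i\varepsilon_j/T|<\varepsilon_j/(2T).$$
*Its component of the unstable spectrum lies in the rectangle*
$$\big((j-\tfrac12)\pi/\ell\big)^2<\operatorname{Re}E<\big((j+\tfrac12)\pi/\ell\big)^2,\qquad 0<\operatorname{Im}E<\tfrac34 .$$

*Proof.* Take $\theta=E_jT+\beta-j\pi$. For $|x|\le2\varepsilon_j/T$, (6) gives
$$(-1)^j\mathcal D_\theta(E_j+x)=\tfrac12(\varepsilon_j^2+T^2x^2)+o(\varepsilon_j^2).$$
By Rouché's theorem the stated disc contains one zero, and $|\mathcal D_\theta|>\varepsilon_j^2/4$ on its boundary. Both facts persist for nearby $\theta$. For small $c_1$, (C) gives the eigenvalue.

It remains to exclude non-real eigenvalues near the top and the vertical sides of the rectangle, uniformly in $\theta$.

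If $\frac12\le\operatorname{Im}E\le1$, then $\Delta(E)$ is within $O(1/j)$ of $[-1,1]$, whereas $\cos(ET+\beta-\theta)$ stays a fixed distance from that interval. Lemma 3 excludes eigenvalues there.

Within bounded distance of either vertical side, $\Delta=O(1/j)$. By Lemma 3 and (C), the eigenvalues there with $|\operatorname{Im}E|\le1$ lie in small discs centred at the real zeros of $\cos(ET+\beta-\theta)$, one in each disc. They are real, because for fixed $\theta$ the spectrum is invariant under $E\mapsto\bar E$.

To see this symmetry, put $m=-iD_tM$ and $A=D_t-E$. The eigenvalue problem becomes $\Theta\phi=AM$ and
$$\big[A(D_t\Theta^{-1})A+\gamma D_tA-D_t\rho D_t\big]M=0.$$
This is an elliptic pencil of index zero whose coefficients are symmetric in $L^2(dt)$. ∎

## 4. Very small gaps force meromorphy

The relation between gap decay and regularity of the potential is classical [15]. For finite-gap potentials, meromorphy of the solutions and its proof by a tau function are also classical [16]. We adapt that idea to infinitely many gaps and add a growth bound.

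Let $\psi_1,\psi_2$ be the solutions of (4) with initial data $(1,0)$ and $(0,1)$ at $\xi=0$.

**Theorem 5.** *Let $q$ be any continuous complex $\ell$-periodic potential. Suppose that, for some $p>1$ and real $k_j=j\pi/\ell+o(1)$,*
$$\|N(k_j)-(-1)^jI\|=O(e^{-j^p}).$$
*Then for each $R>0$ there is an entire function $\tau(\xi)\not\equiv0$ such that $\tau\psi_1$ and $\tau\psi_2$ extend holomorphically from $0\le\xi\le\ell$ to $\mathbb C\times\{|E|<R\}$. These extensions and $\tau$ are bounded by $\exp(C(1+|\xi|)^C)$.*

*Proof.* Rescale so that $\ell=\pi$. Put $k_{-j}=-k_j$ and $\delta_j=|j|e^{-|j|^p}$. For a large integer $j_0$, define circles
$$\Gamma_0:\ |k|=j_0-\tfrac23,\qquad \Gamma_0':\ |k|=j_0-\tfrac12,$$
$$\Gamma_j:\ |k-k_j|=\delta_j,\qquad \Gamma_j':\ |k-k_j|=\tfrac14\qquad(|j|\ge j_0).$$
Let $G$ be the closed common exterior of all the $\Gamma_j$, including $\Gamma_0$.

*Step 1: a Floquet solution.* On $G$, the traceless part $N^\circ$ of $N$ is a nonzero scalar multiple of $\mathsf J+O(1/|k|)$. Outside the circles $\Gamma_j'$ with $j\neq0$, this follows from (5). Inside such a circle, (5), Cauchy's inequalities and the hypothesis give
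$$N^\circ(k)=(\sin\pi k-\sin\pi k_j)\mathsf J+O\big((|k-k_j|+\delta_j)/|j|\big),$$
and $|\sin\pi k-\sin\pi k_j|\ge c|k-k_j|\ge c\delta_j$.

Hence $N(k)$ has a holomorphic eigenvector $(1,\,i+O(1/k))$ on $G$. It gives a Floquet solution
$$\Psi(\xi,k)=\psi_1(\xi,k^2)+(ik+\mu(k))\psi_2(\xi,k^2),$$
where $\mu$ is holomorphic and bounded on $G$, uniformly in $j_0$.

For $0\le\xi\le\pi$ we have $\Psi=e^{ik\xi}(1+O(1/k))$ on $G$. When $\operatorname{Im}k\le0$ this is the Volterra estimate. When $\operatorname{Im}k\ge0$, use that estimate on $[-\pi,0]$ together with $\Psi(\xi)=\Psi(\xi-\pi)/\Psi(-\pi)$.

*Step 2: a linear equation.* For a family $f=(f_j)$, with $f_j$ holomorphic inside $\Gamma_j'$, define
$$(\mathcal C_\xi f)(k)=\sum_j\frac1{2\pi i}\oint_{\Gamma_j}\frac{e^{i(k-\kappa)\xi}\mu(\kappa)f_j(\kappa)}{k-\kappa}\,d\kappa .$$
Take $f_j(k)=\psi_2(\xi,k^2)$ with $0\le\xi\le\pi$. Apply Cauchy's formula to $\Psi e^{-ik\xi}-1$ on $G$, using large outer circles of half-integer radius. Since $\psi_1+ik\psi_2$ is entire in $k$, we obtain
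$$\Psi(\xi,k)=e^{ik\xi}+(\mathcal C_\xi f)(k). \tag{8}$$
We also have
$$\psi_2=b(k)\big(\Psi(\xi,k)-\Psi(\xi,-k)\big),\qquad b(k)=\frac1{2ik+\mu(k)-\mu(-k)}=O(1/k).$$
Let $P_l$ project $L^2(\Gamma_l')$ onto the Hardy space $H^2(\Gamma_l')$ of the interior. Then
$$f=f^0_\xi+K_\xi f, \tag{9}$$
where
$$(f^0_\xi)_l=P_l\big[2ib(k)\sin k\xi\big],\qquad (K_\xi f)_l=P_l\big[b(k)\big(\mathcal C_\xi f(k)-\mathcal C_\xi f(-k)\big)\big].$$
These formulas make sense for all complex $\xi$.

*Step 3: the Fredholm determinant.* Give $\bigoplus_jH^2(\Gamma_j')$ the norm $\big(\sum w_j^2\|f_j\|^2\big)^{1/2}$, where $w_0=1$ and $w_j=\delta_j^{1/2}$ otherwise. Each $\Gamma_l'$ has distance at least $1/6$ from each $\Gamma_j$. The blocks of $K_\xi$ therefore satisfy
$$\|K_{lj}\|\le Cw_lw_je^{2(|l|+|j|+j_0)|\xi|}\quad\text{for }(l,j)\ne(0,0),\qquad \|K_{00}\|\le Cj_0^{-1}e^{2j_0|\xi|},$$
with $C$ independent of $j_0$. The last bound uses the uniform $L^2$ boundedness of the Cauchy transform between the two concentric circles. Fix $j_0$ so large that $\|K_\xi\|<1$ at $\xi=0$ and $(j_0-1)^2>R$.

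Use the orthonormal basis of monomials centred in each disc. Restricting a monomial of degree $a$ from $\Gamma_j'$ to $\Gamma_j$ gains a factor $e^{-ca}$. Also, with $p'=p/(p-1)$,
$$\sum_jw_je^{A|j|}\le\exp\big(C(1+A)^{p'}\big)\qquad(A\ge0).$$
It follows that $K_\xi=B_\xi Q$, where $Q$ is diagonal with entries $e^{-c(|j|+a)}$ for a smaller $c$, the families $B_\xi$ and $f^0_\xi$ are entire, and
$$\|B_\xi\|+\|f^0_\xi\|\le\exp\big(C(1+|\xi|)^{p'}\big).$$

So $K_\xi$ is an entire trace-class family. Put $\tau(\xi)=\det(I-K_\xi)$; then $\tau(0)\neq0$. By [17, Chs. IV–V], both $\tau$ and $\tau(I-K_\xi)^{-1}$ are entire and bounded by $\prod_n(1+s_n(K_\xi))$, where the $s_n$ are the singular values. This product is at most
$$\prod_{j,a}\big(1+\|B_\xi\|e^{-c(|j|+a)}\big)\le\exp\big(C(1+|\xi|)^{3p'}\big).$$
The zeroth component of (9) now proves the assertion for $\psi_2$. For $\psi_1$, use (8) on $\Gamma_0'$ and then Cauchy's formula. ∎

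## 5. Rigidity

**Proposition 6.** *If the potential (4) of a regular wave satisfies the conclusion of Theorem 5, then the wave is flat.*

Assume that the wave is not flat. Then $F$ is nonconstant, since otherwise $\dot Y$ would be constant, hence zero.

### 5.1. The complexified particle path

Let $z^*,v^*$ be the analytic continuations of $\bar z,\bar v$ from real $t$, and continue $Y$ as well. Then
$$\begin{gathered}\dot z=v,\qquad \dot z^*=v^*,\qquad \dot v=i\rho v-i,\qquad\dot v^*=-i\rho v^*+i,\\ Y=\frac{z-z^*}{2i}=-\frac{vv^*}2,\qquad F(z)=v^*+\gamma Y .\end{gathered} \tag{10}$$
In finite depth, Schwarz reflection across the bottom also gives
$$F(z^*-2id)=v+\gamma Y. \tag{11}$$
These relations yield a complex ODE, in the spirit of Lewy [13]:
$$\frac{dY}{d\zeta}=\frac{i\sigma}2\Big(1+\frac{u^2}{2Y}\Big),\qquad u=F(\zeta)-\gamma Y. \tag{12}$$
In finite depth we use it with $(\sigma,\zeta,u)=(1,\ z^*-2id,\ v)$. In infinite depth we use it with $(\sigma,\zeta,u)=(-1,\ z,\ v^*)$.

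**Lemma 7.** *In infinite depth, $Y|_{\mathcal S}$ has no single-valued holomorphic extension to $\Omega$ minus a discrete set.*

*Proof.* An extension would satisfy (12), so $dY/dz=-\frac{i\gamma^2}4Y+O(1)$ wherever $|Y|\ge1$. By Gronwall's inequality its singularities are removable, and it grows at most linearly on downward vertical rays. Being $L$-periodic, it is then bounded. It is real on $\mathcal S$, hence constant by the maximum principle. The wave would be flat. ∎

Set $r(\xi)=dt/d\xi=\rho^{-1/2}$, an $\ell$-periodic function. The function $g$ solves (4) with $E=0$. So, by hypothesis, every solution $n=\psi/g$ of (3) is meromorphic of finite order in $\xi$. So are the $E$-derivatives of any family of solutions whose initial data are polynomial in $E$.

If $\gamma=0$, substitution using (1) shows that there is such a family with
$$n=1-iEt+E^2(iz-t^2/2)+O(E^3).$$
Thus $t(\xi)$ and $z(\xi)$ are meromorphic of finite order.

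If $\gamma\ne0$, then $n=e^{-i\gamma t}$ solves (3) with $E=\gamma$. Hence $r=(i/\gamma)n'/n$ is meromorphic. If $r$ has no pole, Hadamard's theorem shows that it is a polynomial, hence constant by periodicity.

Whenever $r$ is constant, (1) gives
$$z=z_0+t/\rho+z_1e^{i\rho t},\qquad z_1\ne0. \tag{13}$$

There are therefore two cases.

- **Case A:** $\gamma=0$ or $r$ is constant. All functions in (10) are meromorphic of finite order in $\xi$.
- **Case B:** $\gamma\neq0$, and $r$ is meromorphic with at least one pole.

Let $\mathcal R$ be the analytic configuration of $F$ [18]. This is the connected Riemann surface of all its analytic continuations, with poles and algebraic branch points adjoined, including those over infinity. It carries meromorphic functions $\zeta$ and $F$.

We use its basic property. Suppose $a,b$ are meromorphic on a connected Riemann surface, $a$ is nonconstant, and $b=F(a)$ on an open set. Then $(a,b)=(\zeta,F)\circ\pi$ for a holomorphic map $\pi$ into $\mathcal R$.

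### 5.2. Case A is impossible

**Lemma 8.** *Let $a,b$ be as above and defined on $\mathbb C$. Suppose that $b$ has finite order and period $\ell$, and that $a(\xi+\ell)=a(\xi)+L$. Then $\pi:\mathbb C\to\mathcal R$ is a universal covering.*

*Proof.* The universal cover of $\mathcal R$ is not the disc, by Liouville's theorem. It is not the sphere, since a nonconstant periodic $F$ is not algebraic. So it is $\mathbb C$. Lift $\pi,\zeta,F$ to an entire function $f$ and meromorphic functions $Z,\Phi$.

The automorphism $(\zeta,F)\mapsto(\zeta+L,F)$ of $\mathcal R$ lifts to an affine map $A$ with
$$f(\xi+\ell)=A(f(\xi)),\qquad Z\circ A=Z+L,\qquad\Phi\circ A=\Phi.$$
If $A$ had a fixed point, comparing constant Laurent coefficients of $Z$ there would give $L=0$. Thus $A$ is translation by some $P\ne0$.

Choose $x_0$ with $\Phi(x_0)$ finite. Wherever the entire function $e^{2\pi i(f-x_0)/P}$ equals $1$, the nonconstant finite-order function $b$ equals $\Phi(x_0)$. Nevanlinna's second main theorem [19], with the values $0,1,\infty$, shows that this exponential has finite order. Hence $f$ is a polynomial. Since $f(\xi+\ell)=f(\xi)+P$, it is affine. ∎

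*Infinite depth.* Apply the lemma to $(z,\ v^*+\gamma Y)$. A simply connected neighbourhood of $\overline\Omega$ embeds in $\mathcal R$ and lifts to the universal cover. So the inverse function $\xi(z)$ extends from $\mathcal S$ to $\Omega$. Then $Y(\xi(z))$ is meromorphic in $\Omega$, contradicting Lemma 7.

*Finite depth.* By (11), the lemma also applies to $(z^*-2id,\ v+\gamma Y)$. The two coverings differ by an affine map $a(\xi)=a_1\xi+a_0$:
$$z^*-2id=z\circ a,\qquad v+\gamma Y=(v^*+\gamma Y)\circ a. \tag{14}$$

If $r$ is constant, insert (13) in the first identity. The linear terms force $a_1=1$, and the exponential terms then force $z_1=0$, a contradiction. It remains to show that $r$ is constant when $\gamma=0$.

First, $r$ has no poles. At a pole of $r$, the function $t$ has a pole of some order $\nu\ge1$. The equations
$$v'=iv/r-ir,\qquad v^{*\prime}=-iv^*/r+ir \tag{15}$$
give $v\sim-it$ and $v^*\sim it$. Hence $z\sim-it^2/2$ and $z^*\sim it^2/2$. Thus at every pole of $r$,
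$$v^{*2}/z\to-2i,\qquad v^2/z^*\to2i. \tag{16}$$

Consider the preimage under $a$ of such a pole. By (14), $v$ and $z^*$ have poles there of orders $\nu$ and $2\nu$, and $v^2/z^*\to-2i$. The identity $i(z-z^*)z'=v^2z^{*\prime}$ shows that $z$ has a pole of order at most $2\nu$. So $v^*=i(z-z^*)/v$ has a pole of order at most $\nu$. Therefore $r=z^{*\prime}/v^*$ has a pole at this point too, contradicting (16).

Next, $w=rvv^*=v^*z'=vz^{*\prime}$ is doubly periodic. Indeed, it has period $\ell$, and (14) gives $w=a_1\,w\circ a$. So $a_1\ell$ is also a period, which suffices if $a_1\notin\mathbb R$.

Suppose $a_1$ is real. By (14), $z(\xi+a_1\ell)=z(\xi)+L$. Since $z-L\xi/\ell$ is bounded on $\mathbb R$, we get $a_1=1$, and then $a_0$ is a period of $w$. It is not real, because $\mathcal S$ is disjoint from its reflection in the bottom.

Finally, (15) gives
$$r^3=w\Big(\frac1r+i\frac{v'}v\Big)\Big(\frac1r-i\frac{v^{*\prime}}{v^*}\Big).$$
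Let $\mathfrak m(R,\cdot)$ be the Nevanlinna proximity function. Using this identity where $|r|\ge1$, the lemma on the logarithmic derivative [19] yields
$$3\,\mathfrak m(R,r)\le\mathfrak m(R,w)+O(\log R).$$
The function $\log^+|w|$ is doubly periodic and locally integrable, so $\mathfrak m(R,w)$ is bounded along a sequence $R\to\infty$. The entire function $r$ is therefore a polynomial, hence constant. This excludes Case A.

### 5.3. Case B is impossible

**Step 1: a pole of $r$ is a free fall.** Since $r=(i/\gamma)n'/n$, its poles are simple and have purely imaginary residues. Put $s=-it$. Near a pole $\xi_0$, the difference $\xi-\xi_0$ is then a holomorphic function of $e^{-bs/2}$ with a simple zero, for some real $b\neq0$.

Continue $z,v,v^*$ towards $\xi_0$, avoiding the zeros and poles of $r$. This is possible because they solve the linear equations
$$v_s=1-\rho v,\qquad v^*_s=-1+\rho v^*,\qquad z_s=iv. \tag{17}$$
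Write $\mathfrak e$ for any term that is $O(e^{-c|s|})$. After translating $s$, we have, in the sector $|\arg bs|<2\pi/5$,
$$\begin{gathered}\rho=\rho_0e^{-bs}(1+\mathfrak e),\qquad v=s+\mathfrak e,\qquad v^*=2a-s+\mathfrak e,\\ F=v^*-\tfrac\gamma2vv^*=\tfrac\gamma2s^2-(1+\gamma a)s+2a+\mathfrak e,\end{gathered} \tag{18}$$
for constants $a$ and $\rho_0\ne0$.

On the real axis $|e^{-i\gamma t}|=1$, so conjugation interchanges the zeros and poles of this function. We may therefore fix $\xi_0$ to be a pole of $e^{-i\gamma t}$. Then $b$ and $\gamma$ have the same sign.

Let $\mathcal X\subset\mathcal R$ be the connected set where $\zeta$ is a finite local coordinate and $F\ne0,\infty$. For large $R$, the pair $(z(s),F(s))$ maps
$$S=\{|s|>R,\ |\arg\gamma s|<2\pi/5\}$$
into $\mathcal X$.

**Step 2: continuation of (12).** The equation $4Y\,dY=i\sigma(2Y+u^2)\,d\zeta$ defines a nonsingular holomorphic foliation of $\mathcal X\times\mathbb C$. Let $\Lambda$ be the leaf containing the physical solution of (12).

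Every piecewise analytic path in $\mathcal X$ lifts to $\Lambda$, from any point above its origin. This is a case of Painlevé's theorem [20, Ch. 3]. Indeed, over a compact path $|dY/d\zeta|\le C|Y|$ for $|Y|\ge1$, so $Y$ stays bounded. Near any limit point, the local leaves are graphs over a fixed disc or, near $Y=0$, branched double covers of it. Thus the lift always extends. The branch points of $\Lambda\to\mathcal X$ are the countably many points with $Y=0$.

Denote by tildes the continuations of the physical quantities to $\Lambda$. Thus $\tilde v,\tilde v^*$ are $u$ and $-2Y/u$, in this order if $\sigma=1$ and in the opposite order if $\sigma=-1$. Also
$$d\tilde t=-\frac{u\,d\zeta}{2Y},\qquad\tilde\rho=\frac{1-i\,d\tilde v/d\tilde t}{\tilde v}.$$
These are meromorphic on $\Lambda$ and satisfy the velocity equations in (10).

Continue $\tilde\xi=\int\tilde\rho^{1/2}d\tilde t$ along any path avoiding the zeros and poles of $\tilde\rho$ and $d\tilde t$. Since $r$ is meromorphic on all of $\mathbb C$, the following identities persist:
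$$\tilde\rho=r(\tilde\xi)^{-2},\qquad d\tilde t=r(\tilde\xi)\,d\tilde\xi. \tag{19}$$

**Step 3: the leaf over $S$.** Over $S$ we have $d\zeta=iv\,ds$, where $v$ and $F$ are the fixed functions in (18). Equation (12) becomes
$$u_s=F_s+\frac{\sigma\gamma v}2\Big(1+\frac{\gamma u^2}{2(F-u)}\Big). \tag{20}$$
Put $\kappa=u/s$. Let $\Gamma\subset S$ be the ray $\arg\gamma s=0$ if $\sigma=1$, and the ray $\arg\gamma s=\pi/3$ if $\sigma=-1$. Fix a large constant $K$. We need three facts.

(i) *Along any lift of $\Gamma$, $u=O(s^2)$.* If $|u|\ge K|s|^2$, then
$$u_s/u=-\tfrac14\sigma\gamma^2s\,\big(1+O(1/K)+O(1/|s|)\big).$$
By the choice of $\Gamma$, $|u|$ is then decreasing along the ray.

(ii) *From a distant point of such a lift with $|\kappa|>K$, one can move in $\Lambda$ to a point with $K/2\le|\kappa|\le2K$, changing $s$ by at most $1$.* Let the point lie over $s_0$. For $|s-s_0|\le1$ and $|u|\ge K|s_0|$, equation (20) gives
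$$\Big|\frac{ds}{du}\Big|\le C\,\frac{|s_0|^2+|u|}{|s_0|\,|u|^2}.$$
Move $u$ radially inwards until $|u|=K|s_0|$. By (i), the change in $s$ is $O(1/K)+O(\log|s_0|/|s_0|)$.

(iii) *For bounded $\kappa$,* equation (20) reads
$$\kappa_s=P(\kappa)+P_1(\kappa)/s+O(s^{-2}),\qquad P(\kappa)=\begin{cases}\frac\gamma2(3+\kappa^2),&\sigma=1,\\[2pt] \frac\gamma2(1-\kappa^2),&\sigma=-1,\end{cases}$$
where $P_1$ is a polynomial and the remainder is holomorphic.

Now suppose $\Lambda$ has points with $s\to\infty$ at bounded distance from $\Gamma$ and with $\kappa\to\kappa_\infty\in\mathbb C$. If $P(\kappa_\infty)=0$, put $\kappa_e=\kappa_\infty$. Otherwise let $\kappa_e$ be either zero of $P$. In the latter case, follow a fixed path in the $\kappa$-plane that avoids the zeros of $P$. This reaches any given neighbourhood of $\kappa_e$ and changes $s$ by $O(1)$. In both cases we obtain arbitrarily distant points with $\kappa$ arbitrarily close to $\kappa_e$.

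From such a point, follow rays with directions $e^{i\varphi}$ satisfying $\operatorname{Re}(P'(\kappa_e)e^{i\varphi})<0$. These include the directions near $\arg\gamma s=\pm\pi/4$ when $\kappa_e=\pm i\sqrt3$, and near $\arg\gamma s=0$ when $\kappa_e=1$. Along these rays the derivative of $|\kappa-\kappa_e|$ is at most $-c|\kappa-\kappa_e|+C/|s|$.

So the solution extends holomorphically to a sector, with $\kappa=\kappa_e+O(1/s)$. Apply the same estimate to $\kappa-\kappa_e-a_1/s$, where $a_1=-P_1(\kappa_e)/P'(\kappa_e)$. This gives
$$u=\kappa_es+a_1+O(1/s),\qquad -2Y/u=-s/\kappa_e+a_2+O(1/s). \tag{21}$$
These expansions may be differentiated in a smaller sector.

**Step 4: finite depth.** By Steps 2 and 3, $\Lambda$ contains a solution (21) with $\kappa_e=\pm i\sqrt3$. Here $\tilde v=u$, so
$$\frac{d\tilde t}{ds}=-i\kappa_e+O(1/s),\qquad \tilde\rho=\frac2{\kappa_es}+O(s^{-2}),\qquad\frac{d\tilde\xi}{ds}=a_3s^{-1/2}(1+O(1/s)),$$
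with $a_3\ne0$.

Take a distant point $s_0$ on the axis of the sector, and a disc about it of radius $c|s_0|$ with $c$ small. Both $\tilde\rho$ and $\tilde\xi$ are injective on this disc. Its image under $\tilde\xi$ contains a disc of radius comparable to $|s_0|^{1/2}$. So there are two points where $\tilde\xi$ differs by $\ell$ and $\tilde\rho$ takes different values. This contradicts (19) and the periodicity of $r$.

**Step 5: infinite depth.** By Lemma 7, the surjection $\Lambda\to\mathcal X$ is not injective. Lifts of a path avoiding the countably many branch values cannot merge. Hence $\Lambda$ has two points over some point of $\Gamma$. At least one of them starts a lift of $\Gamma$ different from the solution $u=v^*$ of (18). The lift never meets that solution, because the latter has $Y\neq0$.

For $u=v^*$ we have $\kappa\to-1$. Since $P'(-1)=\gamma$, two distinct solutions close to $\kappa=-1$ separate exponentially along $\Gamma$. So the new lift has arbitrarily distant points with $\kappa$ bounded away from $-1$. Using (ii) if necessary, Step 3 applies with $\kappa_\infty\ne-1$. We obtain a solution (21) with $\kappa_e=1$:
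$$\tilde v^*=s+a_1+O(1/s),\qquad\tilde v=-s+a_2+O(1/s).$$

Put $\tilde s=-i\tilde t$, so that $d\tilde s/ds=v/\tilde v=-1+O(1/s)$. By (17),
$$(\tilde v+\tilde v^*)_{\tilde s}=-\tilde\rho\,(\tilde v-\tilde v^*),$$
and hence $\tilde\rho=O(s^{-3})$.

Let $\operatorname{Re}\gamma s\to+\infty$ along a horizontal ray avoiding the zeros of $\tilde\rho$. Then $\tilde\xi$ converges, and by (19) its limit is a pole of $r$. After translating $\tilde s$, the expansions (18) therefore also hold for the new solution. They hold with constants $\tilde a,\tilde b,\tilde\rho_0$, with $\tilde s\sim-s$, and with the same function $F$.

We show that two such descriptions of $F$ are incompatible. By (17),
$$Q:=\gamma-i\frac{dF}{d\zeta}=\frac{1+\frac\gamma2(v+v^*)-\rho v^*}{v}, \tag{22}$$
and the same formula holds with tildes on the right. Put $B=1+\gamma a$ and $\tilde B=1+\gamma\tilde a$. Then $B/s=\tilde B/\tilde s+\mathfrak e$, so $\tilde B=-B$.

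If $B\neq0$, it follows that $\tilde s=-s+\mathfrak e$. The two expansions of $F$ then give $a=\tilde a$, so $B=\tilde B$, a contradiction. Thus $a=\tilde a=-1/\gamma$. The expansions of $F$ now give $\tilde s=-s+\mathfrak e$.

Integrating $(v+v^*)_s=-\rho(v-v^*)$ from infinity yields
$$v+v^*+\frac2\gamma=\rho_0e^{-bs}\Big(\frac{2s+2/\gamma}b+\frac2{b^2}+\mathfrak e\Big).$$
With $x=\gamma/b$, formula (22) becomes
$$vQ=\rho_0e^{-bs}\Big((1+x)s+\frac{2+x+x^2}\gamma+\mathfrak e\Big).$$
The constant term is nonzero because $x$ is real.

The analogous formula holds for $\tilde vQ$, and $\tilde v=-v(1+\mathfrak e)$. Comparing exponential rates gives $\tilde b=-b$. Comparing the polynomial factors shows that the vectors
$$(1+x,\ 2+x+x^2)\qquad\text{and}\qquad(-(1-x),\ 2-x+x^2)$$
are proportional. But their determinant is
$$(1+x)(2-x+x^2)+(1-x)(2+x+x^2)=4.$$
This excludes Case B and proves Proposition 6. ∎

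## 6. Proof of Theorem 1

Choose $1<p<\min(2,\,1+2\delta)$. If $\varepsilon_j\le e^{-j^p}$ for all large $j$, then Lemma 2, Theorem 5 and Proposition 6 show that the wave is flat. Hence $\varepsilon_j>e^{-j^p}$ for infinitely many $j$.

For all large such $j$, Proposition 4 applies. Choose $\theta$ in its interval with $\theta/2\pi$ rational and not an integer. The resulting eigenfunction has a spatial period that is a multiple of $L$. The eigenvalue $\lambda=-iE$ satisfies
$$|\operatorname{Im}\lambda|\sim(j\pi/\ell)^2,\qquad\operatorname{Re}\lambda>\frac{e^{-j^p}}{2T}\ge\exp\big(-|\operatorname{Im}\lambda|^{1/2+\delta}\big).$$
The rectangles in Proposition 4 are disjoint, so these eigenvalues lie in distinct bounded components of the unstable spectrum. ∎
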